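\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{drule}{Derivation rule}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OR}{\textsc{or}}
\newcommand{\Col}[1]{\textsc{$#1$-Coloring}}

\title{Data Reduction for Graph Coloring\\ with the Optimal Leading Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
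Jansen and Pieterse gave a kernel of bitsize $\Oh(k^{\Delta(H)}\log k)$ for \Col{H} parameterized by twin-cover, and showed that for \Col{q} it is optimal up to $k^{o(1)}$ factors. We close this gap, including the leading constant.

First, we prove for every $q\geq 3$ that the optimal bitsize of a kernel for \Col{q}, parameterized by vertex cover or by twin-cover, is $(1\pm o(1))\binom{k}{q-1}\log_2 k$, assuming $\NP\neq\coNP$. The optimal bitsize is attained by a kernel with $\Oh(k^{\lceil q/2\rceil})$ vertices, compared to the earlier $\Oh(k^{q-1})$. For non-bipartite $H$, the factor $\log k$ in the bound of Jansen and Pieterse can be removed exactly when $H$ has no clique on $\Delta(H)+1$ vertices.

Second, under the same assumption, instances of \Col{q} on $n$ vertices cannot be compressed to $o(n^2)$ bits. Both lower bounds come from a general theorem: if the \OR{} of polynomially many instances of any $\NP$ language can be compressed to a $1-\eps$ fraction of their total length, then $\NP=\coNP$.
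\end{abstract}

\section{Introduction}

In the \Col{q} problem we have to decide whether a graph has a proper coloring with $q$ colors. The problem is NP-hard for $q\geq3$, but its instances can be shrunk in polynomial time when they have a small vertex cover. An algorithm that does so is called a kernel. This paper determines how many bits the output of such a kernel needs.

Let $k$ be the size of the vertex cover. Jansen and Kratsch~\cite{JK13} found a kernel of bitsize $\Oh(k^q)$, which Jansen and Pieterse~\cite{JP19} improved to $\Oh(k^{q-1}\log k)$. The main theorem of the latter paper is more general. It concerns \Col{H}, which asks for a homomorphism to a fixed graph $H$, and the smaller parameter twin-cover. It gives a kernel with $\Oh(k^{\Delta(H)})$ vertices and edges and bitsize $\Oh(k^{\Delta(H)}\log k)$. The two papers also rule out bitsize $\Oh(k^{q-1-\eps})$ for \Col{q}, unless $\NP\subseteq\coNP/\mathsf{poly}$. This leaves a gap of $k^{o(1)}$. In particular, it does not tell us whether the logarithm is needed.

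Our first main result is that the optimal bitsize for \Col{q} is
\[
(1\pm o(1))\cdot\binom{k}{q-1}\log_2 k ,
\]
for every $q\geq 3$ and for both parameters. Theorem~\ref{thm:kernel} gives a kernel of bitsize $\binom{k}{q-1}\log_2k+\Oh(k^{q-1})$, which does not need to be given a cover. Theorem~\ref{thm:vc} shows that improving the leading term by a factor $1-\eps$ implies $\NP=\coNP$, even if the output may be an instance of a different problem. Note that $\NP\neq\coNP$ is a weaker assumption than $\NP\not\subseteq\coNP/\mathsf{poly}$.

These theorems also decide, for each non-bipartite $H$, whether the logarithm in the bound $\Oh(k^{\Delta(H)}\log k)$ is needed: this is the case exactly when $H$ contains $K_{\Delta(H)+1}$. For \Col{q}, the bound $\Oh(k^{q-1})$ on the number of edges turns out to be optimal up to a constant factor. The number of vertices, however, can be lowered to $\Oh(k^{\lceil q/2\rceil})$ (Corollary~\ref{cor:vertices}).

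Most of the work goes into the lower bound. The usual method combines $t$ instances of length $s$ into one instance that expresses their \OR{}, and applies the kernel to it. A collapse follows if the result has $\Oh(t\log t)$ bits~\cite{FS11,DvM14}. Since $t$ is polynomial in $s$, this requires a saving by a polynomial factor over the $ts$ input bits. We prove in Theorem~\ref{thm:or} that compression to $(1-\eps)ts$ bits already causes a collapse. The proof applies the compression in a logarithmic number of rounds. After each round it replaces the compressed strings by hashed descriptions that are easy to decode, so that a round increases the sizes involved by only a constant factor. To apply the theorem, we need a composition that wastes almost nothing. Ours stores about $\log_2 k$ input bits in each of about $\binom{k}{q-1}$ vertices, and reads them using $o(k)$ additional vertices in the cover.

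Our second main result concerns graphs on $n$ vertices. Jansen and Pieterse ruled out compression of \Col{3} to $\Oh(n^{2-\eps})$ bits. Theorem~\ref{thm:n} rules out $\delta n^2$ bits for some $\delta>0$, so the adjacency matrix is optimal up to a constant factor. Up to constant factors, both lower bounds extend to \Col{H} for projective cores $H$ (Corollary~\ref{cor:projective}).

\paragraph*{Related work.}
Later work on these problems has focused on the exponent of the kernel size. Berkman and Haviv~\cite{BH25} gave a kernel of bitsize $\Oh(k^{q(H)})$ for \Col{H} parameterized by vertex cover. Here $q(H)$ is the largest size of a minimal vertex set without a common neighbor in $H$. The case of Theorem~\ref{thm:kernel} without the logarithm adapts their marking scheme, which goes back to~\cite{JK13}, to twin-covers. They also gave algebraic kernels, and ruled out bitsize $\Oh(k^{q(H)-1-\eps})$ for projective cores. Piecyk, Pieterse, Rz\k{a}\.{z}ewski, and Wahlstr\"om~\cite{PPRW25} treated the list version, and Haviv~\cite{Hav26} found the exponent for the deletion distance to a disjoint union of cliques. The lower bounds in these papers all lose a factor $k^{\eps}$. A reduction of the number of vertices to about the square root of the bitsize was recently obtained for edge modification problems~\cite{Meta26}.

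The framework for kernel lower bounds was developed in~\cite{BDFH09,FS11,DvM14,BJK14}. Chen, Flum, and M\"uller~\cite{CFM11} used it to exclude reductions of an instance $x$ to size $k^{\Oh(1)}|x|^{1-\eps}$. Fomin and Golovach~\cite{FG26} recently recovered the lower bounds from cross-compositions, with the same exponents, under the assumption $\NP\neq\coNP$. We use their idea of combining a self-reduction with certificates that exhibit two inputs with the same compressed output. Our self-reduction adds random linear equations, as in the work of Valiant and Vazirani~\cite{VV86}. Arranging the inputs of a composition in a table is an idea of Dell and Marx~\cite{DM12}.

\section{Preliminaries}

We write $[n]=\{1,\ldots,n\}$, and all logarithms have base $2$. The \emph{density} of a subset $S$ of a finite set $U$ is $|S|/|U|$. Constants in $\Oh$-notation may depend on $q$ and $H$.

\subsection{Graphs}

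Graphs are finite, undirected, and simple. We denote the maximum degree of $H$ by $\Delta(H)$ and its clique number by $\omega(H)$. An \emph{$H$-coloring} of $G$ is a homomorphism from $G$ to $H$, so \Col{q} is \Col{K_q}. A vertex set is \emph{rainbow} under a coloring if its vertices have pairwise distinct colors. For a vertex set $P$, we let $N(P)$ be the set of vertices outside $P$ with a neighbor in $P$.

Two vertices are \emph{twins} if they have the same closed neighborhood. The classes of this equivalence relation are cliques, called \emph{twin classes}. A \emph{twin-cover} is a vertex set that contains an endpoint of every edge whose endpoints are not twins. Every vertex cover is a twin-cover.

\subsection{Parameterized complexity}

A \emph{generalized kernel of bitsize $h(k)$} is a deterministic polynomial-time algorithm that maps an instance with parameter $k$ to a binary string of length at most $h(k)$. The string must belong to a fixed, arbitrary language if and only if the input is a yes-instance. We speak of a \emph{kernel} if the string encodes an equivalent instance of the same problem, under an encoding that can be decoded in polynomial time. When we give a formula for $h(k)$, it only has to apply to sufficiently large $k$. Our kernels receive only the graph, whereas our lower bounds hold even if a vertex cover of size $k$ is supplied.

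\subsection{Coloring gadgets}

Fix $q\geq3$. Our instances of \Col{q} contain a \emph{palette}, which is a clique $\pi_1,\ldots,\pi_q$. We always name the colors so that $\pi_c$ has color $c$. Edges to the palette can then restrict any vertex to a list of colors.

For a vertex set $S$ and $C\subseteq[q]$, the \emph{test} $\langle S,C\rangle$ is a new vertex adjacent to $S$ and to all $\pi_c$ with $c\notin C$. It can be colored if and only if some color of $C$ is absent from $S$.

The next lemma is standard; see Jaffke and Jansen~\cite{JJ17} for similar gadgets. Circuits have fan-in two. A nondeterministic circuit has additional guessed inputs, and accepts if it outputs true for some guess.

\begin{lemma}\label{lem:control}
Let $U$ be a set of vertices, and let $\Gamma$ be a nondeterministic circuit whose inputs are the bits ``$u$ has color $c$'' for $u\in U$ and $c\in[q]$. In polynomial time we can attach a gadget with $\Oh(|U|+|\Gamma|)$ vertices and edges to $U$ and the palette, such that a coloring of $U$ extends to the gadget if and only if $\Gamma$ accepts it.
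\end{lemma}
\begin{proof}
We first show how to forbid the color pair $(a,b)$ on vertices $(u,v)$. If $a\neq b$, connect $u$ to $v$ by a path whose inner vertices have lists $\{a,c\},\{c,b\}$, for a third color $c$. If $a=b$, use inner vertices with lists $\{a,c\},\{c,d\},\{d,a\}$, where $a,c,d$ are distinct. When $u$ has color $a$, every inner vertex is forced to its second color, so $v$ cannot have color $b$ and can have any other color. When $u$ does not have color $a$, give every inner vertex its first color, and switch the last one to its second color if it conflicts with $v$.

To forbid $(c_1,c_2,c_3)$ on $(v_1,v_2,v_3)$, add a vertex $z$ with list $\{1,2,3\}$ and forbid $(c_i,i)$ on $(v_i,z)$ for each $i\in[3]$. Now represent every input, guessed bit, and gate of $\Gamma$ by a vertex with list $\{1,2\}$. Forbid all inconsistent combinations, as well as a false output.
\end{proof}

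\section{Kernel for $H$-Coloring parameterized by Twin-Cover}\label{sec:kernel}

Fix a non-bipartite graph $H$ and let $\Delta:=\Delta(H)\geq2$. Let $k$ be the minimum size of a twin-cover of the input graph $G$. Each twin class outside the cover constrains the coloring of its neighborhood. The constraints on at most $\Delta$ vertices fit in a table of $\Oh(k^\Delta)$ bits. The remaining ones say that certain sets of $\Delta+1$ vertices are not rainbow, and only these contribute to the leading term.

\subsection{Approximating the twin-cover}

\begin{lemma}\label{lem:cover}
If $Y$ is a twin-cover and $P\not\subseteq Y$ is a twin class, then $N(P)\subseteq Y$. A twin-cover of size at most $2k$ that is a union of twin classes can be found in polynomial time.
\end{lemma}
\begin{proof}
A vertex of $P\setminus Y$ is adjacent to all of $N(P)$ and has no twin there, which proves the first statement. The endpoints of a maximal matching among the edges between non-twins form a twin-cover $X_0$ of size at most $2k$. By the first statement, one of any two adjacent twin classes lies inside $X_0$. So the union of the twin classes inside $X_0$ is still a twin-cover.
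\end{proof}

\subsection{Redundant constraints}

For a set $S$ of $\Delta+1$ vertices, let $\partial S$ be the vector over $\F$, indexed by the vertex sets of size $\Delta$, that has a $1$ exactly at the subsets of $S$. The next lemma is a linear form of the polynomial of Jansen and Pieterse~\cite{JP19}. The same vectors underlie Lov\'asz's bound on the size of hypergraph forests~\cite{Lov79}.

\begin{lemma}\label{lem:span}
Suppose that $\partial S$ lies in the span of $\partial S_1,\ldots,\partial S_r$. If none of $S_1,\ldots,S_r$ is rainbow under some coloring, then neither is $S$.
\end{lemma}
\begin{proof}
Suppose $S$ is rainbow, and let $C$ consist of $\Delta$ of its colors. Consider the linear function that adds up the coordinates of all $\Delta$-sets whose set of colors is $C$. Its value on $\partial S$ is $1$. A set $S_i$ has at most $\Delta$ colors. It has two such subsets if its set of colors is $C$, and none otherwise. So the function vanishes on every $\partial S_i$, a contradiction.
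\end{proof}

For most graphs $H$, the constraints on $\Delta+1$ vertices are not needed at all.

\begin{lemma}\label{lem:brooks}
Let $C$ be a set of $\Delta+1$ vertices of $H$, any $\Delta$ of which have a common neighbor. Then $C$ is a clique, or the components of $H$ that meet $C$ are bipartite.
\end{lemma}
\begin{proof}
Write $C=\{c_0,\ldots,c_\Delta\}$, let $d_i$ be a common neighbor of $C\setminus\{c_i\}$, and let $D=\{d_0,\ldots,d_\Delta\}$. The degree bound gives $N(d_i)=C\setminus\{c_i\}$. Hence the $d_i$ are distinct, and $N(c_j)=D\setminus\{d_j\}$. So $C\cup D$ is a union of components, and it induces a bipartite graph if $C\cap D=\emptyset$. An equality $c_j=d_i$ is only possible for $i=j$, since $H$ has no loops. If $c_i=d_i$, then comparing neighborhoods gives $C=D$. Thus $c_j=d_j$ for all $j$, and $C$ is a clique.
\end{proof}

\subsection{Analysis of the kernelization}

\begin{theorem}\label{thm:kernel}
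Let $H$ be a fixed non-bipartite graph of maximum degree $\Delta$. Then \Col{H}, parameterized by the minimum size $k$ of a twin-cover, has a kernel with $\Oh(k^\Delta)$ vertices and edges. Its bitsize is
\[
\binom{k}{\Delta}\log k+\Oh(k^\Delta)
\]
if $H$ contains $K_{\Delta+1}$, and $\Oh(k^\Delta)$ otherwise.
\end{theorem}
\begin{proof}
If a twin class has more than $\omega(H)$ vertices, we output a fixed no-instance. Otherwise, compute a twin-cover $X$ by Lemma~\ref{lem:cover}. We may assume $|X|\geq2$, as smaller cases can be solved directly. Let $\mathcal P$ be the set of twin classes outside $X$. We build a graph $G'$, starting from $G[X]$. Steps~\ref{k:basis} and~\ref{k:add} are carried out only if $H$ contains $K_{\Delta+1}$.
\begin{enumerate}
\item\label{k:small} For each $S\subseteq X$ with $|S|\leq\Delta$, let $\mu(S)$ be the largest size of a class $P\in\mathcal P$ with $S\subseteq N(P)$, or $0$ if there is none. Add a clique of $\mu(S)$ new vertices, all adjacent to $S$.
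\item\label{k:basis} Go through all $P\in\mathcal P$ and all $S\subseteq N(P)$ of size $\Delta+1$. Select $S$ if $\partial S$ is not in the span of the vectors of the sets selected so far. Let $\mathcal B_P$ contain the sets selected for $P$. Call $P$ \emph{heavy} if $|\mathcal B_P|\log|X|\geq|X|$, and \emph{light} otherwise.
\item\label{k:add} For each heavy $P$, add one vertex with neighborhood $\bigcup\mathcal B_P$. For each light $P$ and each $S\in\mathcal B_P$, add one vertex with neighborhood $S$.
\end{enumerate}
This takes polynomial time. At most $\binom{|X|}{\Delta}$ sets are selected, so $G'$ has $\Oh(k^\Delta)$ vertices and edges.

\begin{claim}
$G$ is $H$-colorable if and only if $G'$ is $H$-colorable.
\end{claim}
\begin{claimproof}
Mapping the new vertices into the classes that gave rise to them yields a homomorphism from $G'$ to $G$. This proves one direction. Now let $f$ be an $H$-coloring of $G'$. We may assume that $f$ avoids the bipartite components of $H$, since these can be mapped to an edge of a non-bipartite component.

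Let $P\in\mathcal P$. We show that no set of $\Delta+1$ vertices of $N(P)$ is rainbow. If $H$ contains $K_{\Delta+1}$, then every selected set has a common neighbor in $G'$ and is therefore not rainbow, so Lemma~\ref{lem:span} applies. Otherwise, by Step~\ref{k:small}, the colors of such a rainbow set would contradict Lemma~\ref{lem:brooks}.

Hence $f(N(P))=f(S)$ for some $S\subseteq N(P)$ with $|S|\leq\Delta$. The clique added for $S$ has at least $|P|$ vertices, and we use its colors on $P$. As there are no edges between classes of $\mathcal P$, this extends $f|_X$ to an $H$-coloring of $G$.
\end{claimproof}

\begin{claim}
$G'$ can be encoded within the stated number of bits.
\end{claim}
\begin{claimproof}
The graph $G[X]$ and the table $\mu$ take $\Oh(k^\Delta)$ bits, which settles the case that $H$ does not contain $K_{\Delta+1}$. Otherwise, we write down the number of heavy classes, and describe the vertex of each by $|X|$ bits. To describe the sets of the light classes, order $X$ and go through its $\Delta$-subsets $T$. For each set $S$ whose first $\Delta$ elements form $T$, write a $1$ followed by the last element of $S$. Then write a $0$ and move to the next $T$. The total length is
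\[
\Oh(k^\Delta)+\sum_{P\in\mathcal P}\min\{|X|,\ |\mathcal B_P|\log|X|\}.
\]
Let $Y$ be a minimum twin-cover. At most $k$ classes lie inside $Y$, and they contribute at most $2k^2$ to the sum. Every other class has $N(P)\subseteq Y$ by Lemma~\ref{lem:cover}. The vectors selected for those classes are linearly independent and supported on the $\Delta$-subsets of $Y$. So there are at most $\binom k\Delta$ of them, and they contribute at most $\binom k\Delta\log(2k)$.
\end{claimproof}
The two claims prove the theorem.
\end{proof}

Unlike the kernel of~\cite{JP19}, the graph $G'$ need not be a subgraph of $G$. Giving up this property also allows us to save vertices.

\begin{corollary}\label{cor:vertices}
For every $q\geq3$, \Col{q} parameterized by twin-cover has a kernel with $\Oh(k^{\lceil q/2\rceil})$ vertices, $\Oh(k^{q-1})$ edges, and bitsize $\binom{k}{q-1}\log k+\Oh(k^{q-1})$.
\end{corollary}
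\begin{proof}
We keep the string produced by Theorem~\ref{thm:kernel} for $H=K_q$, and decode it differently. First recover $G'$ and $X$. A coloring of $X$ extends to $G'$ if and only if it is proper, each $S\subseteq X$ with $|S|\leq q-1$ uses at most $q-\mu(S)$ colors, and no $q$ neighbors of a vertex from Step~\ref{k:add} form a rainbow set. By Lemma~\ref{lem:span}, it suffices to impose the last condition on a basis of at most $\binom{|X|}{q-1}$ sets. We can thus compute a list of $\Oh(k^{q-1})$ forbidden partial colorings of $X$, each on at most $q$ vertices, that captures all conditions.

Let $h=\lceil q/2\rceil\leq q-1$. Take a palette, the set $X$, and two vertices $a_\alpha,b_\alpha$ for each partial coloring $\alpha$ of at most $h$ vertices of $X$. Use Lemma~\ref{lem:control} to enforce that $(a_\alpha,b_\alpha)$ is colored $(3,3)$ if the coloring of $X$ extends $\alpha$, and $(1,2)$ otherwise. This takes $\Oh(k^h)$ vertices and edges. Finally, split each forbidden partial coloring into two parts $\alpha,\beta$ on at most $h$ vertices, and add the edge $a_\alpha b_\beta$. This edge is violated exactly when the forbidden partial coloring occurs.
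\end{proof}

\section{Compressing an OR by a constant factor}\label{sec:or}

This section develops the tool behind our lower bounds. It does not involve graphs.

\begin{definition}[\OR-compression]
An \emph{\OR-compression of rate $\rho$} for a language $A\subseteq\{0,1\}^*$ consists of a polynomial-time algorithm $f$, a language $B$, and a polynomially bounded positive integer function $\tau(s)$ computable in time polynomial in $s$. For all sufficiently large $s$ and all $x_1,\ldots,x_{\tau(s)}\in\{0,1\}^s$, we require that
\begin{itemize}
\item $f(x_1,\ldots,x_{\tau(s)})$ has at most $\rho\cdot s\,\tau(s)$ bits, and
\item $f(x_1,\ldots,x_{\tau(s)})\in B$ if and only if some $x_i$ belongs to $A$.
\end{itemize}
\end{definition}

Throughout the section we fix $0<\eps<1$ and assume that every language in $\NP$ has an \OR-compression of rate $1-\eps$. We will construct short certificates of unsatisfiability. Let $\varphi$ be a CNF formula whose encoding has $n$ bits, and regard it as a formula in $n$ variables. We assume that $n$ is sufficiently large, since finitely many formulas can be handled by a table.

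For $0\leq i\leq n+4$, let $\Omega_i$ be the set of $i\times(n+1)$ matrices over $\F$. We call them the \emph{systems of level $i$}. A system $M$ is \emph{feasible} if some satisfying assignment $a\in\F^n$ of $\varphi$ has $M\binom a1=0$. The only system of level $0$ is feasible if and only if $\varphi$ is satisfiable.

We work from level $n+4$ down to level $0$, and maintain that most systems of the current level have a short proof of infeasibility. Section~\ref{sec:rules} defines these proofs. In Section~\ref{sec:split} we descend one level, which makes the proofs longer but lowers the fraction of exceptions. In Section~\ref{sec:reset} we use the compression to make the proofs short again, at the price of more exceptions.

\subsection{Derivation rules}\label{sec:rules}

Set $\theta:=1-\eps/4$ and $C:=\lceil20/\eps\rceil$. For $0\leq m'\leq m$, a \emph{Toeplitz map} $h\colon\F^{m'}\to\F^m$ has the form $h(w)=Tw+v$, where the matrix $T$ is constant along diagonals. Given its dimensions, it is described by at least $m$ and at most $3m$ bits. The values of a uniformly random Toeplitz map are uniformly distributed and pairwise independent~\cite{MNT93}.

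\begin{definition}[Format]
Fix a level $i\geq1$. A \emph{format} $F$ has a \emph{depth} and a \emph{width} $m$, and assigns a set $F(y)\subseteq\Omega_i$ to each $y\in\F^m$.
\begin{itemize}
\item The format of depth $0$ has width $n^2\cdot i(n+1)$. It reads $y$ as a list of $n^2$ systems, and $F(y)$ is the set of these systems.
\item Let $F$ have depth $j$ and width $m$, and let $h\colon\F^{m'}\to\F^m$ be a Toeplitz map. Then $(F,h)$ is a format of depth $j+1$ and width $Cm'$. It assigns the set $\bigcup_{c=1}^C F(h(w_c))$ to the concatenation of $w_1,\ldots,w_C\in\F^{m'}$.
\end{itemize}
\end{definition}

A \emph{record} is a self-delimiting string that starts with a $1$ and lists a formula, a level, a format $F$, and a string $y$ of the width of $F$. The format is given by its depth and the dimensions and descriptions of its maps. The string $y$ is written out literally. The record is \emph{positive} if $F(y)$ contains a system that is feasible for the listed formula.

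Let $A$ be the language of all strings that consist of a sequence of records followed by zeros, where at least one record is positive. Then $A\in\NP$. Indeed, a verifier guesses a record, guesses at each depth which part $w_c$ to follow, and finally guesses a system and an assignment. No intermediate string is longer than the record. We fix an \OR-compression $(f,B,\tau)$ of rate $1-\eps$ for $A$.

Next we choose the parameters. Let $r$ be the least integer with $2n^2\theta^r\leq1/10$, so that $r=\Oh(\log n)$. Let $d$ be an integer constant with $2n^4C^r\leq n^d$ for all large $n$, and set
\[
s:=n^{d+2},\qquad t:=n\cdot s\,\tau(s),\qquad P:=t\,n^2C^r .
\]
These numbers are polynomial in $n$. A format of depth at most $r$ has width at most $n^d$. A record for $\varphi$ with such a format has $\Oh(n)$ bits apart from $y$ and the descriptions of the maps, and it has at most $s/n$ bits in total.

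A \emph{batch} is a list of $t$ such records. Its \emph{content} is the union of their sets $F(y)$, which consists of at most $P$ systems. Its \emph{label} is computed as follows. Pack the records in order into strings of length $s$, starting a new string whenever the next record does not fit, and pad each string with zeros. Add all-zero strings until their number is a multiple of $\tau(s)$. The label is the list of outputs of $f$ on the consecutive groups of $\tau(s)$ strings. Content and label can be computed in time polynomial in $n$.

\begin{observation}\label{obs:labels}
The label of a batch determines whether its content has a feasible system. If the $t$ formats are fixed and the records have total length $\ell$, then at most $2^{(1-\eps+o(1))\ell}$ different labels occur.
\end{observation}
\begin{proof}
The content has a feasible system if and only if an entry of the label lies in $B$. The formats determine the packing, in which every string but the last is filled to a fraction of at least $1-1/n$. As $\ell\geq t=ns\tau(s)$, there are at most $(1+\Oh(1/n))\,\ell/(s\tau(s))$ groups. Each has fewer than $2^{(1-\eps)s\tau(s)+1}$ possible outputs.
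\end{proof}

For $M\in\Omega_i$ with $i\leq n+3$, a column vector $u\in\F^i$, and a row vector $v\in\F^{n+1}$, define the \emph{child}
\[
M[u,v]:=\begin{pmatrix}M+uv\\ v\end{pmatrix}\in\Omega_{i+1}.
\]
Its null space consists of the vectors $z$ with $Mz=0$ and $vz=0$. The purpose of $u$ is to hide the parent $M$. A \emph{derivation} is a sequence of steps, each of which applies one of the following rules.

\begin{drule}\label{r:base}
If $M\binom a1=0$ has no solution $a\in\F^n$, derive $M$.
\end{drule}

\begin{drule}\label{r:split}
Suppose that children $M[u_l,v_l]$ for $l\in[n-2]$ have been derived, where the $v_l$ are linearly independent. Consider the eight vectors $z$ with $v_lz=1$ for all $l$. If none of them equals $\binom a1$ for a satisfying assignment $a$ of $\varphi$, derive $M$.
\end{drule}

\begin{drule}\label{r:swap}
If two batches have the same label and the entire content of one has been derived, derive the entire content of the other.
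\end{drule}

\begin{lemma}\label{lem:sound}
Every derived system is infeasible. Each step can be written down and checked in time polynomial in $n$.
\end{lemma}
\begin{proof}
Rule~\ref{r:base} is clearly sound, and Rule~\ref{r:swap} is sound by Observation~\ref{obs:labels}. In Rule~\ref{r:split}, a vector $z=\binom a1$ that shows $M$ to be feasible is not among the eight vectors. So $v_lz=0$ for some $l$, and $M[u_l,v_l]$ is feasible. Checking a step only requires linear algebra, decoding records, and evaluating $\varphi$ and $f$.
\end{proof}

\begin{definition}[Covered level]
Level $i$ is \emph{$(\eta,K,D)$-covered} if there is a single derivation of at most $K$ steps with the following property. For all but at most an $\eta$ fraction of the systems $M\in\Omega_i$, it can be extended by at most $D$ steps so that $M$ is derived.
\end{definition}

\subsection{Descending one level}\label{sec:split}

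\begin{lemma}\label{lem:split}
Let $\varphi$ be unsatisfiable and let $\eta\leq1/10$. If level $i+1$ is $(\eta,K,D)$-covered, then level $i$ is $(3\eta/4,\,K,\,nD+1)$-covered.
\end{lemma}
\begin{proof}
Let $\chi$ be the indicator function of the exceptional systems in $\Omega_{i+1}=\Omega_i\times\F^{n+1}$. Let $\psi(M):=\mathbb E_{u,v}\,\chi(M+uv,v)$ be the fraction of exceptional children of $M\in\Omega_i$. Consider the Fourier expansion
\[
\chi(M,v)=\sum_{Q,w}\widehat\chi(Q,w)(-1)^{\langle Q,M\rangle+\langle w,v\rangle}.
\]
Since $\langle Q,uv\rangle=\langle u^{\mathsf T}Q,v\rangle$, averaging over $u$ and $v$ gives
\[
\widehat\psi(Q)=\sum_w\widehat\chi(Q,w)\Pr_u[u^{\mathsf T}Q=w].
\]
For $Q=0$ this equals $\mathbb E\chi\leq\eta$. For $Q\neq0$ the squares of the probabilities sum to $2^{-\operatorname{rank}Q}\leq1/2$, so $\widehat\psi(Q)^2\leq\frac12\sum_w\widehat\chi(Q,w)^2$ by Cauchy--Schwarz. Parseval's identity now yields
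\[
\mathbb E\,\psi^2\leq\eta^2+\eta/2\leq0.6\,\eta .
\]
Hence the fraction of systems with $\psi(M)>0.9$ is at most $0.6\eta/0.81\leq3\eta/4$.

Suppose $\psi(M)\leq0.9$. Then at least $2^{n+1}/10>2^{n-3}$ vectors $v$ occur in a non-exceptional child of $M$, so $n-2$ of them are linearly independent. We derive the corresponding children in at most $nD$ steps. As $\varphi$ is unsatisfiable, Rule~\ref{r:split} then derives $M$.
\end{proof}

\subsection{Shortening the derivations}\label{sec:reset}

Suppose that a dense set of tuples is partitioned into few classes. The next lemma finds representatives of many classes inside a small product set. The product structure matters, because it allows each record to be decoded without looking at the others.

\begin{lemma}\label{lem:shrink}
Let $m_1,\ldots,m_t\leq m$, and let a non-empty set $S\subseteq\prod_{l}\F^{m_l}$ of density $2^{-\delta}$ be partitioned into classes. Then there are Toeplitz maps $h_l\colon\F^{m'_l}\to\F^{m_l}$ and a set $S'\subseteq\prod_l\F^{m'_l}$ with the following properties, where $h:=h_1\times\cdots\times h_t$, $L:=\sum_l m_l$, and $L':=\sum_l m'_l$.
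\begin{enumerate}
\item[(a)] $h$ maps the elements of $S'$ into pairwise distinct classes, each of size at least $2^{L-L'}$.
\item[(b)] $S'$ has density at least $2^{-\delta-\lambda}$, where $\lambda:=2t\log(2m+2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $b\in\{0,\ldots,m\}^t$, call a non-empty set of tuples \emph{$b$-regular} if, for each $l\in[t]$, every prefix $(y_1,\ldots,y_{l-1})$ that occurs in it is continued by exactly $2^{b_l}$ values $y_l$. Such a set has $2^{|b|}$ elements, where $|b|:=\sum_l b_l$.

Every non-empty set $Q$ of tuples has a regular subset of size at least $|Q|(2m+2)^{-t}$. To see this, group the prefixes of length $t-1$ by the rounded-down logarithm $b_t$ of their number of continuations. Keep the group that accounts for the most tuples, and keep exactly $2^{b_t}$ continuations of each of its prefixes. This loses a factor of at most $2(m+1)$. Then apply induction to the remaining set of prefixes.

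Choose such a subset in every class. There are $(m+1)^t$ vectors $b$. So for one of them, the number $J$ of classes whose chosen subset is $b$-regular satisfies
\[
J\cdot2^{|b|}\geq|S|\,(2m+2)^{-t}(m+1)^{-t}.
\]
Set $m'_l:=m_l-b_l$, so that $L-L'=|b|$. Pick the maps $h_l$ independently and uniformly at random.

For a fixed set of $2^{b_l}$ values, let $Z$ count the points that $h_l$ maps into it. By pairwise independence, $\mathbb EZ=1$ and $\mathbb EZ^2\leq2$. Thus $\Pr[Z>0]\geq(\mathbb EZ)^2/\mathbb EZ^2\geq1/2$. By revealing $h_1,\ldots,h_t$ in turn and extending a prefix each time, we see that the image of $h$ meets a fixed $b$-regular set with probability at least $2^{-t}$.

Fix maps for which the image meets at least $2^{-t}J$ of the $J$ chosen subsets. Let $S'$ contain one preimage from each subset that is met. Then (a) holds, and $|S'|2^{-L'}\geq2^{-t}J\,2^{|b|-L}\geq2^{-\delta}(2m+2)^{-2t}$, which is (b).
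\end{proof}

In the next lemma, the point is that the new bound on the length of an extension does not depend on $D$.

\begin{lemma}\label{lem:reset}
If a level $i\geq1$ is $(\eps/100,K,D)$-covered, then it is also $(1/10,\,K+PD,\,P)$-covered.
\end{lemma}
\begin{proof}
Let $\mathcal G\subseteq\Omega_i$ be the set of non-exceptional systems. Its density is at least $1-\eps/100\geq2^{-\eps/50}$. Let $\sigma:=i(n+1)\leq2n^2$ be the number of bits of a system, and let $j^*\leq r$ be the least integer with $\sigma\theta^{j^*}\leq1/10$. Define
\[
T_j:=tn^2C^j,\qquad \Lambda_j:=\sigma\theta^jT_j,\qquad\lambda:=2t\log(2n^d+2).
\]
In round $j$, a batch will stand for $T_j$ systems, and its strings will have at most $\Lambda_j$ bits in total. So the number of bits per system drops by a factor $\theta$ in each round. Once $t$ formats are fixed, we identify a tuple $y=(y_1,\ldots,y_t)$ of strings of the corresponding widths with the batch that it defines.

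\begin{claim}\label{claim:rounds}
For each $0\leq j\leq j^*$, there are formats $F_1,\ldots,F_t$ of depth $j$ and total width $L_j$, a set $S_j$ of batches with these formats, and pairwise disjoint sets $R_j(y)\subseteq\mathcal G^{T_j}$ for $y\in S_j$, such that:
\begin{enumerate}
\item[(i)] $L_j\leq\Lambda_j$, and the descriptions of all maps in the formats have at most $\eps\Lambda_j/4$ bits in total;
\item[(ii)] $S_j$ has density $2^{-\delta_j}$ among the $2^{L_j}$ batches, where $\delta_j+2\lambda\leq\eps T_j/40$;
\item[(iii)] each $R_j(y)$ has density at least $2^{-L_j}$ in $\Omega_i^{T_j}$;
\item[(iv)] for each $g\in R_j(y)$, the entries of $g$ can be derived from the content of $y$ in at most $2C^j-2$ steps, and vice versa.
\end{enumerate}
\end{claim}
\begin{claimproof}
A batch of depth $0$ is just a list of $T_0$ systems. Take $S_0:=\mathcal G^{T_0}$ and $R_0(y):=\{y\}$. Property (ii) holds since $\delta_0\leq\eps T_0/50$ and $\lambda=\Oh(t\log n)=o(T_0)$. The other properties are immediate.

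Suppose that the claim holds for some $j<j^*$. Then $\Lambda_j>T_j/10\geq tn^2/10$. By (i), the records of a batch have total length at most
\[
(1+\eps/4)\Lambda_j+\Oh(tn)=(1+\eps/4+o(1))\Lambda_j .
\]
Partition $S_j$ by label. By Observation~\ref{obs:labels}, there are at most $2^{(1-\eps/2)\Lambda_j}$ classes. Apply Lemma~\ref{lem:shrink} with $m=n^d$ to obtain $h$, $S'$, and $L'$. By (a), the size of $S'$ is at most the number of classes. Together with (b) and (ii), this gives
\[
L'\leq\log|S'|+\delta_j+\lambda\leq(1-\eps/2)\Lambda_j+\eps T_j/40\leq\theta\Lambda_j .
\]

The new formats are $(F_l,h_l)$ for $l\in[t]$. Their total width is $L_{j+1}=CL'\leq C\theta\Lambda_j=\Lambda_{j+1}$. Their maps take at most $(\eps/4+3)\Lambda_j$ bits. This is at most $\eps\Lambda_{j+1}/4$, since $\eps C\theta\geq15$. So (i) holds.

A batch with the new formats corresponds to a list $(w^1,\ldots,w^C)$ of elements of the domain of $h$, where its $l$-th string is the concatenation of $w^1_l,\ldots,w^C_l$. Its content is the union of the contents of the old batches $h(w^1),\ldots,h(w^C)$. Let $S_{j+1}:=(S')^C$. Then
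\[
\delta_{j+1}+2\lambda\leq C(\delta_j+\lambda)+2\lambda\leq C(\delta_j+2\lambda),
\]
which gives (ii).

For $w\in S'$, let $R'(w)$ be the union of the sets $R_j(y)$ over all $y$ in the class of $h(w)$. By (a) and (iii), these unions are pairwise disjoint and have density at least $2^{L_j-L'}2^{-L_j}=2^{-L'}$. Hence the sets
\[
R_{j+1}(w^1,\ldots,w^C):=R'(w^1)\times\cdots\times R'(w^C)
\]
are pairwise disjoint and satisfy (iii).

Finally, let $g\in R'(w)$, say $g\in R_j(y)$ where $y$ has the same label as $h(w)$. One application of Rule~\ref{r:swap} passes between the contents of $y$ and $h(w)$, in either direction. So $2C^j-1$ steps pass between the entries of $g$ and the content of $h(w)$. Doing this for all $C$ parts takes at most $C(2C^j-1)\leq2C^{j+1}-2$ steps, which gives (iv).
\end{claimproof}

We finish with a counting argument like that of Fortnow and Santhanam~\cite{FS11}. Take $j=j^*$, any $y\in S_j$, and any $g\in R_j(y)$. All entries of $g$ lie in $\mathcal G$, so we can add them to the given derivation using at most $T_jD\leq PD$ steps. This is our new derivation.

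Let $\mathcal G'$ be the set of systems that occur in some tuple of $R_j(y)$. Using (iv) twice, we can derive any one of them in at most $4C^r\leq P$ further steps. Since $R_j(y)\subseteq(\mathcal G')^{T_j}$, properties (iii) and (i) show that $\mathcal G'$ has density at least $2^{-L_j/T_j}\geq2^{-1/10}>9/10$.
\end{proof}

\subsection{Analysis of the certificate}

\begin{theorem}\label{thm:or}
If there is an $\eps>0$ such that every language in $\NP$ has an \OR-compression of rate $1-\eps$, then $\NP=\coNP$.
\end{theorem}
\begin{proof}
A certificate for $\varphi$ is a derivation of the system of level $0$. By Lemma~\ref{lem:sound}, it can be checked efficiently and exists only if $\varphi$ is unsatisfiable. It remains to find one of polynomial length when $\varphi$ is unsatisfiable.

A fixed $a\in\F^n$ satisfies $M\binom a1=0$ for a $2^{-(n+4)}$ fraction of the systems of level $n+4$. So Rule~\ref{r:base} applies to at least $15/16$ of them, and this level is $(1/10,0,P)$-covered.

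Let $\kappa$ be a constant with $(3/4)^\kappa\leq\eps/10$. We descend to level $0$ by Lemma~\ref{lem:split}. After every $\kappa$ descents the fraction of exceptions is at most $\eps/100$, and we apply Lemma~\ref{lem:reset} unless we have reached level $0$. Throughout this process,
\[
\eta\leq1/10,\qquad D\leq(n+1)^\kappa P,\qquad K\leq(n+4)(n+1)^\kappa P^2 .
\]
Level $0$ has only one system, which therefore cannot be exceptional. It is derived in at most $K+D$ steps. So unsatisfiability is in $\NP$.
\end{proof}

\section{Kernel lower bound for $q$-Coloring parameterized by Vertex Cover}

We now compose strings with almost $\binom k{q-1}\log k$ bits in total into one graph with a vertex cover of size $k$. Nearly all of the cover consists of \emph{storage vertices}. For nearly every set of $q-1$ storage vertices, we add a test on this set and one further vertex $z_u$. The name $u$ of that vertex holds about $\log k$ input bits.

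To read these bits, we give the colors $3,\ldots,q$ to $q-2$ storage vertices, and use only the colors $1$ and $2$ on the others. The tests that contain all $q-2$ special vertices then act as equality constraints, and all other tests are satisfied. If every $z_u$ is colored by the $j$-th bit of its name, these equalities copy stored bits to the storage vertices. The difficulty is that we cannot afford a separate gadget for each storage vertex. We therefore arrange the storage vertices in a table, and control them through its rows and columns.

\begin{theorem}\label{thm:vc}
Let $q\geq3$ and $0<\eps<1$. Unless $\NP=\coNP$, \Col{q} parameterized by the size $k$ of a vertex cover has no generalized kernel of bitsize $(1-\eps)\binom{k}{q-1}\log k$.
\end{theorem}
\begin{proof}
Suppose that such a generalized kernel exists, and let $A\in\NP$. We construct an \OR-compression of rate $1-\eps/2$ for $A$. For convenience, we write binary strings over the alphabet $\{1,2\}$.

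Choose an integer $d$ with $d/(d+1)\geq1-\eps/2$. Take it so large that, for large $s$, the strings of length $s$ in $A$ are recognized by a nondeterministic circuit of size at most $s^d$ that can be built in polynomial time. Let $g:=s^d$ and $w:=\lfloor\log g\rfloor$. An \emph{address} is a tuple $\alpha=(i_2,\ldots,i_q,p_3,\ldots,p_q)$ with $1\leq i_2<\cdots<i_q\leq g$ and $p_3,\ldots,p_q\in[s]$. We compose
\[
\tau(s):=\binom g{q-1}s^{q-2}\,w
\]
inputs $x^{\alpha,j}\in\{1,2\}^s$, indexed by an address $\alpha$ and a number $j\in[w]$. The graph $G$ is built as follows.

\begin{enumerate}
\item Create a palette, storage vertices $v_{i,p}$ for $i\in[g]$ and $p\in[s]$, and vertices $z_u$ for $u\in\{1,2\}^w$. We say that $v_{i,p}$ lies in \emph{row} $i$.
\item\label{c:store} For each address $\alpha$ and each $p\in[s]$, let $u(\alpha,p):=(x^{\alpha,1}_p,\ldots,x^{\alpha,w}_p)$ and add the test
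\[
\big\langle\{z_{u(\alpha,p)},\,v_{i_2,p},\,v_{i_3,p_3},\ldots,v_{i_q,p_q}\},\ [q]\big\rangle .
\]
Since the rows in an address increase, any $q-1$ storage vertices occur together in at most one of these tests.
\item\label{c:switch} For each $i\in[g]$ and $c\in\{3,\ldots,q\}$, add a vertex $e_{i,c}$ and the tests $\langle\{v_{i,p},e_{i,c}\},\{2,c\}\rangle$ for all $p\in[s]$. Giving color $2$ to $e_{i,c}$ excludes color $c$ from row $i$.
\item\label{c:probe} A \emph{probe of color $c\geq3$} consists of new vertices $r_1,\ldots,r_g,y_1,\ldots,y_s$ and the tests $\langle\{v_{i,p},r_i,y_p\},\{1,2,c\}\rangle$ for all $i\in[g]$ and $p\in[s]$. For each $c\in\{3,\ldots,q\}$, add two probes $\Pi_{c,1}$ and $\Pi_{c,2}$ of color $c$. Add one more probe $\Pi_0$ of color $3$.
\item\label{c:control} Apply Lemma~\ref{lem:control} to the vertices $z_u$ and $e_{i,c}$ and the vertices $r_i,y_p$ of all probes. The circuit guesses an address $\alpha$ and a number $j\in[w]$, and checks that:
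\begin{enumerate}
\item[(a)] each $z_u$ has color $u_j$;
\item[(b)] $e_{i,c}$ has color $2$ whenever $i\neq i_c$;
\item[(c)] in each $\Pi_{c,b}$, vertex $r_{i_c}$ has color $c$ and vertex $y_{p_c}$ has color $b$;
\item[(d)] in $\Pi_0$, vertex $r_{i_2}$ has color $3$, and the colors of $y_1,\ldots,y_s$ form a string in $A\cap\{1,2\}^s$.
\end{enumerate}
\end{enumerate}

\begin{claim}
If $G$ is $q$-colorable, then some input belongs to $A$.
\end{claim}
\begin{claimproof}
Take a proper coloring, and let $(\alpha,j)$ be a guess for which the circuit accepts. By (b), a color $c\geq3$ occurs on storage vertices only in row $i_c$. By (c), the probe $\Pi_{c,b}$ excludes color $3-b$ from $v_{i_c,p_c}$, for both $b=1$ and $b=2$. As the rows of $\alpha$ are distinct, $v_{i_c,p_c}$ has color $c$ for each $c\geq3$, and row $i_2$ uses only the colors $1$ and $2$.

Let $p\in[s]$. The test for $(\alpha,p)$ from Step~\ref{c:store} now forces $v_{i_2,p}$ to have the color of $z_{u(\alpha,p)}$, which is $x^{\alpha,j}_p$ by (a). By (d), the test on $v_{i_2,p}$ in $\Pi_0$ forces $y_p$ to have the same color. So the string in (d) is $x^{\alpha,j}$, and it belongs to $A$.
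\end{claimproof}

\begin{claim}
If some input belongs to $A$, then $G$ is $q$-colorable.
\end{claim}
\begin{claimproof}
Suppose $x^{\alpha,j}\in A$. Give color $u_j$ to each $z_u$. For $c\geq3$, give color $c$ to $v_{i_c,p_c}$, and call these $q-2$ vertices \emph{special}. Any other storage vertex lies in at most one test from Step~\ref{c:store} together with all special vertices. If there is such a test, give the vertex the color of the vertex $z_u$ in that test. Otherwise give it color $1$.

A test from Step~\ref{c:store} that contains all special vertices now misses color $1$ or $2$. Every other such test misses a color $c\geq3$. Moreover, row $i_2$ spells $x^{\alpha,j}$. Give color $1$ to $e_{i_c,c}$ and color $2$ to all other vertices $e_{i,c}$. Then the tests from Step~\ref{c:switch} can be colored as well.

Consider a probe of color $c$. Let $i^*:=i_c$ if it is $\Pi_{c,b}$, and $i^*:=i_2$ if it is $\Pi_0$. Give each $y_p$ the color of $v_{i^*,p}$, except that $y_{p_c}$ gets color $b$ in $\Pi_{c,b}$. Thus every $y_p$ has color $1$ or $2$. Give color $c$ to $r_{i^*}$, and give all other $r_i$ the color of $y_{p_c}$.

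In a test for row $i^*$, the storage vertex has the same color as $y_p$ or as $r_{i^*}$. So one of the colors $1,2,c$ is missing. In a test for another row, color $c$ is missing unless the storage vertex is $v_{i_c,p_c}$. In that case $r_{i_c}$ and $y_{p_c}$ have the same color, so again a color is missing.

Finally, conditions (a)--(d) hold, so the coloring extends to the gadget of Step~\ref{c:control}.
\end{claimproof}

It remains to compare the sizes. The tests are pairwise non-adjacent, so the other vertices form a vertex cover. Step~\ref{c:control} is applied to $\Oh(g)$ vertices. The circuit needs $\Oh(\log g)$ gates for each of them, and at most $g$ more gates for membership in $A$. Since $\log g=o(s)$, the cover has size
\[
k=gs+\Oh(g\log g)=(1+o(1))\,s^{d+1}.
\]
It follows that $w=(1+o(1))\frac d{d+1}\log k$, and hence
\[
s\,\tau(s)=\binom g{q-1}s^{q-1}w=(1+o(1))\,\frac d{d+1}\binom k{q-1}\log k .
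\]
The graph $G$ is built in polynomial time. As $1-\eps<(1-\eps/2)^2$, the generalized kernel maps it to at most $(1-\eps/2)\,s\,\tau(s)$ bits when $s$ is large. This rate does not depend on $A$, so Theorem~\ref{thm:or} gives $\NP=\coNP$.
\end{proof}

Combining this with Section~\ref{sec:kernel} gives our first main result.

\begin{corollary}\label{cor:main}
Assume $\NP\neq\coNP$, and let the parameter $k$ be vertex cover or twin-cover.
\begin{enumerate}
\item For $q\geq3$, \Col{q} has a kernel of bitsize $(1+o(1))\binom k{q-1}\log k$, and the leading constant cannot be lowered. It has no kernel with $o(k^{q-1})$ edges, and none with $o(\sqrt{k^{q-1}\log k})$ vertices.
\item For non-bipartite $H$, \Col{H} has a kernel of bitsize $\Oh(k^{\Delta(H)})$ if and only if $H$ does not contain $K_{\Delta(H)+1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
Every vertex cover is a twin-cover, so Theorems~\ref{thm:kernel} and~\ref{thm:vc} apply to both parameters. A graph with $m$ edges can be written in $\Oh(m\log m)$ bits after deleting isolated vertices, and a graph with $n$ vertices in $\Oh(n^2)$ bits. This gives the first statement. For the second, note that $H$ is $(\Delta(H)+1)$-colorable. If it contains $K_{\Delta(H)+1}$, then \Col{H} is therefore the same problem as \Col{(\Delta(H)+1)}.
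\end{proof}

\section{Sparsification lower bound for $q$-Coloring}

For the parameterization by the number of vertices, we store the inputs in the edges of a bipartite graph. Here we can afford a constant number of gadget vertices for every vertex.

\begin{theorem}\label{thm:n}
For every $q\geq3$ there is a $\delta>0$ such that \Col{q} parameterized by the number of vertices $n$ has no generalized kernel of bitsize $\delta n^2$, unless $\NP=\coNP$.
\end{theorem}
\begin{proof}
Let $A\in\NP$. As before, let $g=s^d$ bound the size of a nondeterministic circuit for $A$, and let $N:=gs$. We compose $\tau(s):=Ng$ inputs $x^{i,j}\in\{1,2\}^s$, with $i\in[N]$ and $j\in[g]$. Their total length is $N^2$.
\begin{enumerate}
\item Create a palette, vertices $a_i$ for $i\in[N]$, and vertices $b_{j,p,c}$ for $j\in[g]$, $p\in[s]$, and $c\in\{1,2\}$.
\item\label{n:data} Connect $a_i$ to $b_{j,p,c}$ if $x^{i,j}_p\neq c$.
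\item Use Lemma~\ref{lem:control} to enforce that some $a_i$ has color $3$, and that there are $j\in[g]$ and $x\in A\cap\{1,2\}^s$ such that $b_{j,p,x_p}$ has color $3$ for all $p\in[s]$.
\end{enumerate}
In a proper coloring, $a_i$ is adjacent to none of these vertices $b_{j,p,x_p}$. So $x^{i,j}=x\in A$. Conversely, suppose $x=x^{i,j}\in A$. Give color $3$ to $a_i$ and the vertices $b_{j,p,x_p}$, color $1$ to the other $a$-vertices, and color $2$ to the other $b$-vertices. This extends to a proper coloring.

The circuit guesses $x$, checks that $x\in A$, and evaluates one disjunction over $i$ and one over $j$. So it has $\Oh(N)$ gates, and the graph has $n\leq\gamma N$ vertices for a constant $\gamma$ that depends only on $q$. For $\delta:=1/(2\gamma^2)$, a generalized kernel of bitsize $\delta n^2$ gives an \OR-compression of rate $1/2$ for $A$. Now apply Theorem~\ref{thm:or}.
\end{proof}

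Both constructions carry over to the target graphs considered by Berkman and Haviv~\cite{BH25}. A graph $H$ is a \emph{projective core} if every homomorphism from $H$ to itself is an automorphism, and every homomorphism $f$ from a direct power $H^r$ to $H$ with $f(x,\ldots,x)=x$ for all $x$ is a coordinate projection.

\begin{corollary}\label{cor:projective}
Let $H$ be a non-bipartite projective core, and assume $\NP\neq\coNP$. Then \Col{H} on $n$ vertices has no generalized kernel of bitsize $o(n^2)$. If $q(H)\geq3$, then \Col{H} parameterized by vertex cover has no generalized kernel of bitsize $o(k^{q(H)-1}\log k)$.
\end{corollary}
\begin{proof}
We use the standard gadgets for projective cores. Add a copy of $H$ to the instance; we may assume that it is colored by the identity. Consider a relation on $V(H)$, written as a table with $r$ rows whose columns are distinct and non-constant. To impose it on a tuple of vertices, add a copy of $H^r$, identify its diagonal with the copy of $H$, and identify the columns of the table with the given vertices. By projectivity, exactly the rows of the table extend to this gadget.

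For the second statement, let $q:=q(H)$ and identify $[q]$ with a minimal set without a common neighbor in $H$. Take the graph from Theorem~\ref{thm:vc}, whose cover induces $o(k)$ edges. Restrict each vertex of the cover to $[q]$, and replace each edge inside the cover by the inequality relation on $[q]$. A vertex outside the cover can still be colored exactly when its neighborhood misses a color of $[q]$. We obtain an equivalent instance whose cover is larger by a factor that depends only on $H$.

For the first statement, take the graph from Theorem~\ref{thm:n} for $q=3$, and identify $[3]$ with any three vertices of $H$. Restrict all vertices to $[3]$, and replace the $\Oh(N)$ edges not added in Step~\ref{n:data} by the inequality relation. A shortest odd cycle of $H$ contains a walk $h_1h_2h_3h_4$ with $h_1h_4\notin E(H)$, where possibly $h_1=h_4$. Give each $a$-vertex a new partner that is forced to $h_1$ if the vertex has color $3$, and to $h_3$ otherwise. Give each $b$-vertex a new partner that is forced to $h_4$ if the vertex has color $3$, and to $h_2$ otherwise. Move the edges of Step~\ref{n:data} to the partners. We obtain an equivalent instance whose number of vertices is larger by a factor that depends only on $H$.

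In both cases, the generalized kernel would give an \OR-compression of rate $1/2$ for every language in $\NP$, contrary to Theorem~\ref{thm:or}.
\end{proof}

For example, a Kneser graph $K(m,r)$ with $m>2r$ is a projective core with $q(H)=m-2r+2$, and Berkman and Haviv~\cite{BH25} gave a kernel of bitsize $\Oh(k^{m-2r+1}\log k)$ for it. By Corollary~\ref{cor:projective}, that kernel is optimal up to a constant factor.

\section{Conclusion}

Assuming $\NP\neq\coNP$, we have determined the optimal bitsize of a kernel for \Col{q}, parameterized by vertex cover or twin-cover, up to a factor $1+o(1)$. We have also identified the graphs $H$ for which the bound $\Oh(k^{\Delta(H)}\log k)$ needs its logarithm.

Two questions remain open here. We do not determine the optimal bitsize for every $H$; for many targets it is far below $k^{\Delta(H)}$~\cite{BH25}. We also do not determine the optimal number of vertices for \Col{q}, for which our bounds are of order $\sqrt{k^{q-1}\log k}$ and $k^{\lceil q/2\rceil}$. In particular, we do not know whether \Col{3} has a kernel with $\Oh(k^{2-\eps})$ vertices.

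Theorem~\ref{thm:or} is not specific to coloring. It turns a composition of arbitrary $\NP$ languages into a lower bound that matches the number of input bits the composition stores. It may therefore help to decide whether the logarithms in other kernels based on low-degree polynomials are needed.

\end{document}
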